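\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Wandering and non-mixing within coadjoint orbits]{Wandering solutions and non-mixing of the 3D Euler equations within coadjoint orbits}
\author{Claude}
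\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known proofs that the three-dimensional Euler equations are non-mixing use invariants of the vorticity. Khesin asked whether mixing still fails inside a single coadjoint orbit, where all such invariants are constant. We show that it does, in every H\"older class $C^k$ with $k>1$ non-integer and on every closed oriented Riemannian three-manifold. In each coadjoint orbit with non-zero vorticity, and at each energy, the wandering solutions form an open and dense set. We also construct infinitely many locally Lipschitz first integrals that are nowhere locally constant on these energy levels, and hence are not functions of the energy and the Casimirs. Both results come from an exact law for the polarization of the vorticity at infinitely small scales: it turns in a fixed sense and encloses a constant area.
\end{abstract}

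\maketitle

\section{Introduction}

Let $(M,g)$ be a closed oriented Riemannian three-manifold with volume form $\mu$. The velocity $u$ and the pressure $P$ of an inviscid incompressible fluid filling $M$ solve the Euler equations
\begin{equation}\label{eq:euler}
\partial_tu+\nabla_uu=-\nabla P,\qquad \operatorname{div}u=0 .
\end{equation}
For every non-integer $k>1$ they generate a local flow $\varphi_t$ on the space $\X^k$ of divergence-free fields of H\"older class $C^k$ \cite{EM}. This flow is not complete in general \cite{OAI,ABC}, and $\varphi_t(U)$ will denote the image of those points of $U$ at which $\varphi_t$ is defined.

Two basic questions about $\varphi_t$ are whether it mixes open sets and whether it is recurrent. A point is \emph{wandering} if it has a neighborhood $U$ such that $\varphi_t(U)\cap U=\emptyset$ for all large $|t|$. One wandering point rules out both properties. In two dimensions, Nadirashvili \cite{Na} found wandering solutions in an annulus (see also \cite{DEJ}), and Shnirelman \cite{Sh} found them in the Lagrangian phase space of the torus, for flows of finite regularity.

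In three dimensions, non-mixing was proved by Khesin, Kuksin and Peralta-Salas \cite{KKP1,KKP2} with KAM theory, in the $C^k$-topology with $k>4$. Cardona and Torres de Lizaur \cite{CT} reached the $C^1$-topology by means of contact geometry, which settled \cite[Problem 31]{KMS}, and obtained new continuous first integrals from embedded contact homology. Further invariants appear in \cite{Kh,CCT}.

All of these three-dimensional arguments rest on Kelvin's theorem: a solution stays in one coadjoint orbit of the group of volume-preserving diffeomorphisms. They proceed by finding Casimirs, that is, quantities that are constant on each orbit. Khesin \cite{Kh} pointed out that such obstructions are kinematic, and proposed the following corrected form of the problem \cite[Problem 6]{Kh}: \emph{are the 3D Euler equations non-mixing within the coadjoint orbits?} The same note records that the existence of wandering solutions in three dimensions is open.\\

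Our first result answers Khesin's question in the H\"older classes. To state it, let $\D^k$ be the group of volume-preserving $C^k$ diffeomorphisms isotopic to the identity, and $\D^\infty$ its subgroup of smooth elements. The particle flow of a solution in $\X^k$ is a path in $\D^k$. We write $\psi\cdot u$ for the coadjoint action of $\D^k$ on $\X^k$, which satisfies $\curl(\psi\cdot u)=\psi_*\curl u$. A coadjoint orbit $\Orb=\D^k\cdot u_0$ carries the quotient topology of $\D^k$, for which the trajectories of $\varphi_t$ are continuous. We call it the \emph{orbit topology}, and use it unless we say otherwise. We denote by $\Orb_e$ the set of fields in $\Orb$ with energy $\E(u)=\int_M|u|^2\mu$ equal to $e$. If $\curl u_0\equiv0$ the orbit is a point, and we call all other orbits \emph{non-trivial}.

\begin{theorem}\label{thm:wander}
Let $(M,g)$ be a closed oriented Riemannian three-manifold and $k>1$ a non-integer. For every non-trivial coadjoint orbit $\Orb\subset\X^k$ and every energy $e$, the wandering points of the Euler flow on $\Orb_e$ are open and dense in $\Orb_e$. More precisely, for each $u$ in a dense subset of $\Orb_e$ and each $T>0$, there is a neighborhood $U$ of $u$ in $\Orb$ such that
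$$\varphi_t(U)\cap(\chi\cdot U)=\emptyset\qquad\text{for all }|t|\geq T\text{ and all }\chi\in\D^\infty .$$
\end{theorem}

Thus these solutions do not come back even if one is allowed to rearrange them by an arbitrary smooth diffeomorphism. Nothing is assumed about the metric, the helicity, the zeros of the vorticity or the size of the solution at intermediate times. The theorem applies in particular to the orbit of any smooth field that is not irrotational.

Our second result is that the energy and the Casimirs do not exhaust the continuous conserved quantities.

\begin{theorem}\label{thm:int}
Let $(M,g)$ and $k$ be as above. To each infinite set $N\subset\N$ one can associate a functional $\I_N:\X^k\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $\I_N$ is a first integral of the Euler equations. It is Lipschitz on bounded subsets of $\X^k$, and continuous on each orbit for the orbit topology.
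\item Let $\Orb$ be a non-trivial orbit and $U$ a neighborhood of a point $u$ in $\Orb_e$. There is $c>0$ such that each number in $(\I_N(u),\I_N(u)+c]$ equals $\I_N(v)$ for some $v\in U$ that satisfies $\I_{N'}(v)=\I_{N'}(u)$ for all $N'$ disjoint from $N$.
\item Every non-empty open subset of such an $\Orb_e$ meets infinitely many sets $U_i\subset\Orb_e$, open for both the orbit topology and the $C^k$-norm, such that
$$\varphi_t(U_i)\cap U_j=\emptyset\qquad\text{for all }t\text{ and all }i\neq j .$$
\end{enumerate}
\end{theorem}

In particular, the Euler flow on $\Orb_e$ is not topologically transitive, whichever of the two topologies is used.\\

Both theorems are proved by testing the vorticity $\omega$ against wave packets of higher and higher frequency, centered at a point $x$ and oscillating in the direction of a covector $\xi$. This produces a bounded sequence of vectors in the complexified plane $\ker\xi$, which we call the \emph{polarization}. In the limit of infinite frequency, the nonlinear Euler equations act on it through a linear ODE. Seen from the moving particle, this ODE preserves area and turns every vector in a sense fixed by the sign of the conserved number $\xi(\omega)$. Conservation of area gives Theorem~\ref{thm:int}. For Theorem~\ref{thm:wander}, we first use the conserved areas to force a returning solution to bring a chosen particle back to its place, together with its tangent space. We then compare the rotations along a segment of covectors on which $\xi(\omega)$ goes from $0$ to $1$. One end does not turn and the other always turns the same way, so the twist between them cannot be undone.

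The idea of extracting monotone and conserved quantities from the singularities of a solution is due to Shnirelman \cite{Sh}, and that of obstructing recurrence by a twist goes back to Nadirashvili \cite{Na}. A different monotone angle was recently found in two dimensions by Alazard and Said \cite{AS}. Our ODE is the amplitude equation of short-wave stability theory \cite{FV,LH}, whose conservation of area is classical. Its Lagrangian form was used by Preston \cite{Pr} to locate conjugate points. What makes these ideas work inside an orbit is vortex stretching. A $C^k$ diffeomorphism turns a smooth three-dimensional vorticity into one that is only $C^{k-1}$, so the polarization can be prescribed without changing any Casimir. This has no analog in two dimensions.

The method needs the full H\"older class, which is not separable, because the polarization vanishes on the $C^k$-closure of the smooth fields. We prove nothing for orbits of $\D^\infty$ or of its Sobolev completions, and we do not claim that Theorem~\ref{thm:wander} holds for the norm topology.\\

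Section~\ref{s:prelim} recalls the coadjoint action and develops a calculus for wave packet coefficients. In Section~\ref{s:pol} we define the polarization and compute its evolution. Section~\ref{s:data} shows how to prescribe it within an orbit and an energy level. Theorem~\ref{thm:wander} is proved in Section~\ref{s:wander}, and Theorem~\ref{thm:int} in Section~\ref{s:int}.

\section{Coadjoint orbits and wave packets}\label{s:prelim}

From now on $(M,g)$ and $k$ are fixed, and $\norm{\cdot}_r$ is the $C^r$-norm. All our charts are smooth and satisfy $\mu=dx_1\wedge dx_2\wedge dx_3$. Estimates that are uniform over $M$ refer to a fixed finite atlas of such charts.

\subsection{The coadjoint action and the Euler flow}

Given $\psi\in\D^k$ and $u\in\X^k$, we define $\psi\cdot u$ as the divergence-free field whose dual one-form differs from $\psi_*u^\flat$ by an exact form. The vorticity $\omega=\curl u$ is defined by $\iota_\omega\mu=du^\flat$, so $\curl(\psi\cdot u)=\psi_*\omega$ is of class $C^{k-1}$. By Schauder estimates $\psi\cdot u\in\X^k$, and its norm is bounded when $u$ is bounded and $\psi$ is close to the identity.

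We measure $\norm{\psi-\id}_k$ through an embedding of $M$ in a Euclidean space. Right translations of $\D^k$ are homeomorphisms, and therefore the sets
$$U_\eps(u)=\{\psi\cdot u\mid \psi\in\D^k,\ \norm{\psi-\id}_k<\eps\}$$
form a basis of open neighborhoods of $u$ for the orbit topology.

We use the following form of the classical local theory and of Kelvin's theorem.

\begin{theorem}[see \cite{EM,AK}]\label{thm:lwp}
For each $K>0$ there are $T_0,K'>0$ such that every $u_0\in\X^k$ with $\norm{u_0}_k\leq K$ generates a unique solution $u_t$ of \eqref{eq:euler} on $[-T_0,T_0]$ that is bounded in $C^k$ and continuous in time with values in $C^1$. It satisfies $\norm{u_t}_k\leq K'$ and $\E(u_t)=\E(u_0)$. Its particle flow, given by $\dot\phi_t=u_t\circ\phi_t$ and $\phi_0=\id$, is a continuous path in $\D^k$, and
\begin{equation}\label{eq:kelvin}
u_t=\phi_t\cdot u_0 .
\end{equation}
\end{theorem}

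Iterating this theorem defines the local flow $\varphi_t$.

\subsection{Wave packet coefficients of H\"older functions}

Set
$$\delta=\min\{1,k-1\},\qquad\gamma=\frac{\delta}{k+2},\qquad\lambda_n=2^{2^n},\qquad\rho_n=\lambda_n^{\gamma-1}.$$
Our packets have frequency $\lambda_n$ and width $\rho_n$. They contain many wavelengths, since $\lambda_n\rho_n=\lambda_n^\gamma$, and yet they are narrow enough that
\begin{equation}\label{eq:narrow}
\rho_n^{\,r+\delta}=o(\lambda_n^{-r})\qquad\text{for }0<r\leq k .
\end{equation}
For a triple $p=(x,\xi,\theta)$ with $x\in\R^3$, $\xi$ a non-zero covector and $\theta\in C_c^\infty(\R^3)$, and for a function $f$ defined near $x$, put
$$I_n(f;p)=\int_{\R^3}f(x+\rho_ny)\,\theta(y)\,e^{-i\lambda_n\rho_n\xi(y)}\,dy .$$
This makes sense for large $n$. If $\psi$ is a volume-preserving $C^k$ diffeomorphism defined near $x$ and $F=D\psi(x)$, we write
$$\psi p=(\psi(x),\ \xi\circ F^{-1},\ \theta\circ F^{-1}).$$
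The next lemma says that, to leading order, $I_n$ obeys the rules of a first variation.

\begin{lemma}\label{lem:calc}
Let $r\in\{k-1,k\}$ and let $f,h$ be of class $C^r$.
\begin{itemize}
\item[(a)] $|I_n(f;p)|\leq C\norm{f}_r\norm{\theta}_{L^1}(\lambda_n|\xi|)^{-r}+O(\lambda_n^{-\infty})$, where the norm of $f$ is taken on a ball of fixed radius around $x$ and $C$ does not depend on $p$. If $f$ is smooth near $x$, then $I_n(f;p)=O(\lambda_n^{-\infty})$.
\item[(b)] $I_n(fh;p)=f(x)I_n(h;p)+h(x)I_n(f;p)+o(\lambda_n^{-r})$.
\item[(c)] If $r=k$, then $I_n(\partial_jf;p)=i\lambda_n\xi_jI_n(f;p)+o(\lambda_n^{1-k})$.
\item[(d)] If $f$ is defined near $\psi(x)$, then
$$I_n(f\circ\psi;p)=I_n(f;\psi p)+Df(\psi(x))\,I_n(\psi;p)+o(\lambda_n^{-r}),$$
where the term containing $Df$ is omitted when $r=k-1$.
\end{itemize}
The error terms are uniform as long as the norms involved are bounded, $(x,\xi)$ stays in a compact set on which $\xi\neq0$, and $\theta$ stays in a bounded subset of $C_c^\infty$.
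\end{lemma}

\begin{proof}
(a) After multiplying by a cutoff, we may assume that $f$ has compact support. Let $G$ be a Schwartz function whose Fourier transform equals $1$ near the origin and is supported in the ball of radius $1/2$. Put $\ell=\lambda_n|\xi|$ and $G_\ell(z)=\ell^3G(\ell z)$. The integral of $G$ is $1$ and its other moments vanish, so Taylor's formula gives $\norm{f-G_\ell*f}_\infty\leq C\norm{f}_r\ell^{-r}$. This accounts for the first term. By Fourier inversion,
$$I_n(G_\ell*f;p)=(2\pi)^{-3}\int\widehat G(\zeta/\ell)\,\widehat f(\zeta)\,e^{i\zeta\cdot x}\,\widehat\theta\big(\rho_n(\lambda_n\xi-\zeta)\big)\,d\zeta .$$
On the support of the integrand, the argument of $\widehat\theta$ has length at least $\lambda_n^\gamma|\xi|/2$. Hence the integral is $O(\lambda_n^{-\infty})$. This proof works for every non-integer $r>0$, which gives the claim for smooth $f$.

(b) Write $f=P+R$ and $h=Q+S$, where $P$ and $Q$ are the Taylor polynomials at $x$ of degree $\lfloor r\rfloor$. On the support of the packet, $R$ and $S$ are $O(\rho_n^r)$. Up to a polynomial, $fh-f(x)h-h(x)f$ equals
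$$(P-f(x))S+(Q-h(x))R+RS=O(\rho_n^{r+\delta}).$$
We conclude by (a) and \eqref{eq:narrow}.

(c) Integration by parts gives the main term and the remainder $-\rho_n^{-1}I_n(f;x,\xi,\partial_j\theta)$, which is $O(\lambda_n^{1-k-\gamma})$ by (a).

(d) Now write $f=P+R$ with $P$ the Taylor polynomial at $\psi(x)$. Applying (b) with exponent $k$ to products of components of $\psi$, we get
$$I_n(P\circ\psi;p)=DP(\psi(x))\,I_n(\psi;p)+o(\lambda_n^{-k}).$$
This is $O(\lambda_n^{-k})$, so it is negligible if $r=k-1$. Next,
$$\psi(x+\rho_ny)=\psi(x)+\rho_nFy+O(\rho_n^{1+\delta}).$$
If $r<1$, replacing $R(\psi(x+\rho_ny))$ by $R(\psi(x)+\rho_nFy)$ causes an error $O(\rho_n^{(1+\delta)r})$. If $r>1$, the error is $O(\rho_n^{r+\delta})$, because $DR=O(\rho_n^{r-1})$ at these points. In both cases it is $o(\lambda_n^{-r})$ by \eqref{eq:narrow}. After this replacement, the change of variables $y\mapsto Fy$ turns the integral into $I_n(R;\psi p)=I_n(f;\psi p)+O(\lambda_n^{-\infty})$.

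Each of these estimates is uniform in the sense stated.
\end{proof}

\section{Polarization of vorticities}\label{s:pol}

\subsection{Definition and behavior under the coadjoint action}

A \emph{probe} on $M$ is a triple $p=(x,\xi,\theta)$, where $\xi\in T_x^*M\setminus0$ and $\theta\in C_c^\infty(T_xM)$ is non-negative with integral $1$. The group $\D^k$ acts on probes by the formula above. We write $\hat\psi$ for the induced action of $\psi$ on covectors. For two sequences, $b_n\simeq b_n'$ means that $b_n-b_n'\to0$.

\begin{defi}
Let $u\in\X^k$ have vorticity $\omega$. The \emph{polarization} of $u$ at the probe $p$ is the sequence
$$a_n(u,p)=\lambda_n^{k-1}I_n(\omega;p)\in T_xM\otimes\C,$$
computed in a chart around $x$.
\end{defi}

\begin{lemma}\label{lem:action}
Up to $\simeq$, the polarization does not depend on the chart. Let $\psi\in\D^k$ and $F=D\psi(x)$, and put $\eta_n(\psi,p)=\lambda_n^kF^{-1}I_n(\psi;p)$, using charts around $x$ and $\psi(x)$. Then
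\begin{equation}\label{eq:action}
F^{-1}a_n(\psi\cdot u,\psi p)\simeq a_n(u,p)+i\,\xi(\omega)\,\eta_n(\psi,p).
\end{equation}
If $\psi$ is smooth near $x$, then $\eta_n(\psi,p)\simeq0$.
\end{lemma}

\begin{proof}
We have $(\psi_*\omega)\circ\psi=\sum_j\omega^j\partial_j\psi$. Apply Lemma~\ref{lem:calc}(d) to the left side, and (b) and (c) to the right side. We obtain
$$I_n(\psi_*\omega;\psi p)=F\,I_n(\omega;p)+i\lambda_n\,\xi(\omega)\,I_n(\psi;p)+o(\lambda_n^{1-k}),$$
which is \eqref{eq:action}. The last claim follows from Lemma~\ref{lem:calc}(a). The same computation for a change of chart, which is smooth, gives the first claim.
\end{proof}

For $\psi$ close to the identity we use the same chart at $x$ and $\psi(x)$. Lemma~\ref{lem:calc}(a) then gives
\begin{equation}\label{eq:bounds}
\begin{split}
\limsup_n|a_n(u,p)|&\leq C\norm{u}_k\,|\xi|^{1-k},\\
\limsup_n|\eta_n(\psi,p)|&\leq C\norm{\psi-\id}_k\,|\xi|^{-k},
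\end{split}
\end{equation}
with $C$ independent of the probe.

The polarization determines the corresponding coefficient $v_n(u,p)=\lambda_n^kI_n(u;p)$ of the velocity. Indeed, Lemma~\ref{lem:calc}(b),(c), applied to $\operatorname{div}u=0$ and to $\iota_\omega\mu=du^\flat$, shows that $\xi(v_n)\simeq0$ and $a_n\simeq i\,\xi^\sharp\times v_n$. Let $Jw=|\xi|^{-1}\xi^\sharp\times w$. On the plane $\ker\xi$ this operator is the rotation by a right angle, and so
\begin{equation}\label{eq:biot}
\xi(a_n)\simeq0,\qquad v_n\simeq\frac{i}{|\xi|}\,Ja_n .
\end{equation}
Changing $a_n$ by a sequence that tends to zero, we regard it from now on as an element of $\ker\xi\otimes\C$.

\subsection{Evolution under the Euler equations}

\begin{prop}\label{prop:evol}
Let $u_t$ be a solution in $\X^k$ with vorticity $\omega_t$ and particle flow $\phi_t$. Let $p=(x,\xi,\theta)$ be a probe and $s=\xi(\omega_0)$. Denote by $|\xi|_t$ and $J_t$ the norm of $\xi$ and the operator $J$ for the inner product $\phi_t^*g$ on $T_xM$. Define real linear maps $B_t$ of $\ker\xi$ by
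\begin{equation}\label{eq:ode}
\dot B_t=-\frac{s}{|\xi|_t}\,J_tB_t,\qquad B_0=\id .
\end{equation}
Then, for every $t$ in the interval of existence,
$$a_n(u_t,\phi_tp)\simeq D\phi_t(x)\,B_t\,a_n(u_0,p).$$
\end{prop}

\begin{proof}
By \eqref{eq:kelvin} we have $(\hat\phi_t\xi)(\omega_t)=s$ for all $t$. It follows that the statement for two consecutive time intervals implies it for their union. We may therefore work on a compact time interval on which $\phi_t(x)$ stays in one chart. On it, the errors in Lemma~\ref{lem:calc}, and hence those in \eqref{eq:action} and \eqref{eq:biot}, are uniform in $t$.

Let $F_t=D\phi_t(x)$ and $z_n(t)=\lambda_n^kI_n(\phi_t;p)$. Since $\dot\phi_t=u_t\circ\phi_t$, Lemma~\ref{lem:calc}(d) gives
$$\dot z_n=v_n(u_t,\phi_tp)+Du_t(\phi_t(x))\,z_n+o(1).$$
As $\dot F_t=Du_t(\phi_t(x))F_t$, the vector $\eta_n(t)=F_t^{-1}z_n(t)$ satisfies
$$\dot\eta_n=F_t^{-1}v_n(u_t,\phi_tp)+o(1),\qquad\eta_n(0)=o(1).$$
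Put $b_n(t)=a_n(u_0,p)+is\,\eta_n(t)$. By \eqref{eq:kelvin} and \eqref{eq:action}, $F_tb_n(t)=a_n(u_t,\phi_tp)+o(1)$. The map $F_t$ is an orientation-preserving isometry from $\phi_t^*g$ to $g$, so \eqref{eq:biot} yields
$$F_t^{-1}v_n(u_t,\phi_tp)=\frac{i}{|\xi|_t}J_tb_n+o(1).$$
Hence $\dot b_n=-s|\xi|_t^{-1}J_tb_n+o(1)$, and Gronwall's inequality gives $b_n(t)\simeq B_ta_n(u_0,p)$.
\end{proof}

The plane $\ker\xi$ has an area form that does not depend on the metric:
$$A_\xi(w,w')=\mu(w_0,w,w'),\qquad\text{where }\xi(w_0)=1 .$$
We will need two properties of \eqref{eq:ode}. First, $B_t$ preserves $A_\xi$, because $J_t$ has zero trace. Second, each solution $b(t)=B_tw$ satisfies
\begin{equation}\label{eq:turn}
A_\xi(b,\dot b)=-\frac{s}{|\xi|_t^2}\,(\phi_t^*g)(b,b),
\end{equation}
so that it always turns in the same sense.

\subsection{A transported function on the cotangent bundle}

For $a\in\ker\xi\otimes\C$ let $q_\xi(a)=A_\xi(\re a,\im a)$. This is a real quadratic form with $q_\xi(ia)=q_\xi(a)$. It is proportional to the signed area of the ellipse traced by $\re(ae^{i\tau})$, and also to the mean helicity of a plane wave with this vorticity profile.

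\begin{defi}
For $u\in\X^k$ and an infinite set $N\subset\N$, define $H_N(u):T^*M\setminus0\to[0,\infty)$ by
$$H_N(u)(\xi)=|\xi(\omega)|^{2k-1}\,\sup_\theta\ \limsup_{n\in N}\big|q_\xi\big(a_n(u,(x,\xi,\theta))\big)\big|,$$
where $x$ is the base point of $\xi$.
\end{defi}

This function is even in $\xi$, since replacing $\xi$ by $-\xi$ conjugates $a_n$. It need not be continuous in $\xi$. We abbreviate $\nu(\xi)=|\xi(\omega)|/|\xi|$, which is at most $\norm{\omega}_\infty$.

\begin{prop}\label{prop:H}
For each $K>0$ there is $C_K>0$ such that the following hold for every $N$ and all $u,u'\in\X^k$ of norm at most $K$.
\begin{itemize}
\item[(a)] $H_N(u)\leq C_K\,\nu^{2k-1}$.
\item[(b)] $\norm{H_N(u)-H_N(u')}_\infty\leq C_K\norm{u-u'}_k$.
\item[(c)] $\norm{H_N(\psi\cdot u)\circ\hat\psi-H_N(u)}_\infty\leq C_K\norm{\psi-\id}_k$ for $\psi\in\D^k$ close to the identity.
\item[(d)] $H_N(\chi\cdot u)\circ\hat\chi=H_N(u)$ for every $\chi\in\D^\infty$.
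\item[(e)] $H_N(u_t)\circ\hat\phi_t=H_N(u_0)$ along every solution of the Euler equations.
\end{itemize}
\end{prop}

\begin{proof}
We have $|q_\xi(a)-q_\xi(a')|\leq|\xi|^{-1}(|a|+|a'|)\,|a-a'|$. Write $H_N(u)$ as the product of $\nu^{2k-1}$ and $|\xi|^{2k-1}\sup_\theta\limsup_{n\in N}|q_\xi(a_n)|$. By \eqref{eq:bounds} and the linearity of $a_n$ in $u$, both factors are bounded and Lipschitz in $u$ on bounded sets, uniformly in $\xi$. This proves (a) and (b).

The number $\xi(\omega)$, the form $q_\xi$ and the set of admissible functions $\theta$ are all preserved when $\xi$, $\omega$ and $a$ are moved by a volume-preserving linear map. In (c) and (d), the only change therefore comes from the last term of \eqref{eq:action}. By \eqref{eq:bounds}, its size is asymptotically at most $C\nu|\xi|^{1-k}\norm{\psi-\id}_k$, which gives (c). It tends to zero for a smooth diffeomorphism, which gives (d). Finally, (e) follows from Proposition~\ref{prop:evol}, because $B_t$ is real and preserves $A_\xi$.
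\end{proof}

\section{Isovortical perturbations with prescribed data}\label{s:data}

In this section we change the polarization of a field by a diffeomorphism close to the identity, and then correct the energy by a smooth one.

\subsection{Diffeomorphisms with prescribed oscillations}

We say that $\psi$ \emph{fixes $x_0$ to first order} if $\psi(x_0)=x_0$ and $D\psi(x_0)=\id$. Such a map fixes every probe at $x_0$.

\begin{lemma}\label{lem:insert}
There is $C_0>0$, depending only on $(M,g)$ and $k$, with the following property. Let $x_0\in M$ and $0<\kappa\leq1$. Let $(\xi_n)$ be a sequence in a compact subset of $T_{x_0}^*M\setminus0$, and let $c_n\in\ker\xi_n\otimes\C$ satisfy $|c_n|\leq\kappa|\xi_n|^{-k}$. Then there is $\psi\in\D^k$ with $\norm{\psi-\id}_k\leq C_0\kappa$, smooth away from $x_0$ and fixing $x_0$ to first order, such that
\begin{equation}\label{eq:insert}
\eta_n(\psi,p)\simeq\widehat\theta\big(\lambda_n^\gamma(\xi-\xi_n)\big)\,c_n+\widehat\theta\big(\lambda_n^\gamma(\xi+\xi_n)\big)\,\overline{c_n}
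\end{equation}
for every probe $p=(x_0,\xi,\theta)$.
\end{lemma}

Here $\widehat\theta(0)=1$, and $\widehat\theta$ tends to zero at infinity. Along a set of indices on which $\xi_n$ is a fixed covector $\zeta$, we therefore have $\eta_n\simeq c_n$ if $\xi=\zeta$, and $\eta_n\simeq0$ if $\xi\neq\pm\zeta$.

\begin{proof}
Take a chart centered at $x_0$ in which $g(x_0)$ is Euclidean. Fix a smooth function $\beta$ equal to $1$ on the unit ball and supported in the ball of radius $2$, and put
$$\beta_n(x)=\beta\big(x/(n\rho_n)\big)-\beta(nx/\rho_n),\qquad\ell_n=\lambda_n|\xi_n| .$$
The function $\beta_n$ is supported in the shell $\{\rho_n/n\leq|x|\leq2n\rho_n\}$. Since $\rho_{n+1}=\rho_n^2$, we can choose $n_0$ so that for $n\geq n_0$ the shells are disjoint and lie in the chart, $n/\rho_n\leq\ell_n$, and $\ell_{n+1}\geq2\ell_n\geq2$. For these $n$, use the Euclidean curl to define the divergence-free fields
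\begin{align*}
Z_n&=\nabla\times\Big(\frac{2\beta_n}{\lambda_n^{k+1}|\xi_n|^2}\,\re\big(i(\xi_n\times c_n)\,e^{i\lambda_n\xi_n\cdot x}\big)\Big)\\
&=2\lambda_n^{-k}\beta_n\re\big(c_ne^{i\lambda_n\xi_n\cdot x}\big)+o(\lambda_n^{-k}).
\end{align*}
They satisfy $|D^jZ_n|\leq C_j\kappa\ell_n^{j-k}$ for all $j$.

Let $\id+f_n$ be the time-one map of $Z_n$. In the variable $\ell_nx$, the field $Z_n$ and all its derivatives are $O(\kappa\ell_n^{1-k})$. In that variable, $f_n$ therefore differs from $Z_n$ by $O(\kappa^2\ell_n^{2-2k})$ in every $C^j$-norm. Going back to $x$,
$$|D^jf_n|\leq C_j\kappa\ell_n^{j-k},\qquad f_n=Z_n+o(\lambda_n^{-k}).$$
Set $\psi=\id+f$ with $f=\sum_{n\geq n_0}f_n$. The derivatives of $f$ of order at most $m=\lfloor k\rfloor$ are bounded by $C\kappa$. Since the $\ell_n$ are lacunary and $0<k-m<1$,
$$|D^mf(x)-D^mf(y)|\leq C\kappa\sum_n\ell_n^{m-k}\min\{1,\ell_n|x-y|\}\leq C\kappa|x-y|^{k-m}.$$
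So $\norm{\psi-\id}_k\leq C_0\kappa$. The same estimate shows that $\sum Z_n$ is of class $C^k$. Its time-one map is $\psi$, which thus belongs to $\D^k$. It is smooth away from the origin. It fixes the origin to first order, because the series converges in $C^1$ and each term vanishes near the origin.

It remains to compute $\lambda_n^kI_n(\psi;p)$. The identity map contributes $O(\lambda_n^{-\infty})$. For large $n$, the terms $f_j$ with $j<n$ vanish on the support of the packet. Those with $j>n$ contribute $O(\lambda_n^k\lambda_{n+1}^{-k})$. Finally, $\beta_n(\rho_ny)\to1$ boundedly for $y\neq0$, so the contribution of $f_n$ is the right side of \eqref{eq:insert} up to $o(1)$.
\end{proof}

\subsection{Isolated maxima}

The next proposition raises $H_N$ at a single pair of opposite covectors, until it exceeds all its other values on a given set.

\begin{prop}\label{prop:peak}
Let $u\in\X^k$, let $N\subset\N$ be infinite, and let $\eps>0$. Let $S\subset T^*M\setminus0$ be a set on which $\xi(\omega)$ is not identically zero, and put $m=\sup_SH_N(u)$. Then there are $\zeta\in S$ with $\zeta(\omega)\neq0$ and $m'>m$ with the following property. For each $h\in(m,m']$ there is $\psi\in\D^k$ with $\norm{\psi-\id}_k<\eps$, fixing the base point of $\zeta$ to first order, such that
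\begin{itemize}
\item[-] $H_N(\psi\cdot u)(\pm\zeta)=h$,
\item[-] $H_N(\psi\cdot u)\circ\hat\psi=H_N(u)$ away from $\pm\zeta$,
\item[-] $H_{N'}(\psi\cdot u)\circ\hat\psi=H_{N'}(u)$ everywhere, for each $N'$ disjoint from $N$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\kappa\in(0,1]$ with $C_0\kappa<\eps$. There is $\zeta\in S$ such that
$$H_N(u)(\zeta)+\tfrac12\kappa^2\nu(\zeta)^{2k+1}>m .$$
If $m=0$, any $\zeta\in S$ with $\zeta(\omega)\neq0$ will do. If $m>0$, Proposition~\ref{prop:H}(a) shows that $\nu$ is bounded away from zero at the points where $H_N(u)\geq m/2$, and it suffices to take $H_N(u)(\zeta)$ close to $m$. Let $s=\zeta(\omega)$, which is not zero. Choose a probe $p=(x_0,\zeta,\theta)$ whose polarization $a_n=a_n(u,p)$ satisfies
\begin{equation}\label{eq:near}
|s|^{2k-1}\limsup_{n\in N}|q_\zeta(a_n)|+\tfrac12\kappa^2\nu(\zeta)^{2k+1}>m .
\end{equation}

Let $e_1,e_2$ be an orthonormal basis of $\ker\zeta$. For $n\notin N$ put $c_n=0$. For $n\in N$ we take $c_n$ among the four vectors $\pm\kappa|\zeta|^{-k}(e_1\pm ie_2)/\sqrt2$, for which
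$$|s|^{2k-1}|q_\zeta(isc_n)|=\tfrac12\kappa^2\nu(\zeta)^{2k+1}.$$
Choose the inner sign so that $q_\zeta(isc_n)\,q_\zeta(a_n)\geq0$. By the parallelogram law, the outer sign can then be chosen so that
\begin{equation}\label{eq:boost}
|q_\zeta(a_n+isc_n)|\geq|q_\zeta(a_n)|+|q_\zeta(isc_n)| .
\end{equation}

For $\tau\in[0,1]$, let $\psi_\tau$ be given by Lemma~\ref{lem:insert} with $\xi_n=\zeta$ and the vectors $\tau c_n$. The second and third properties hold for $\psi_\tau$, by \eqref{eq:action} and \eqref{eq:insert} at $x_0$, and by the smoothness of $\psi_\tau$ at the other points. Moreover,
$$H_N(\psi_\tau\cdot u)(\zeta)=|s|^{2k-1}\sup_{\theta'}\ \limsup_{n\in N}\big|q_\zeta\big(a_n(u,(x_0,\zeta,\theta'))+is\tau c_n\big)\big| .$$
By \eqref{eq:bounds} this is a continuous function of $\tau$. It is at most $m$ for $\tau=0$. By \eqref{eq:near} and \eqref{eq:boost}, its value $m'$ for $\tau=1$ is larger than $m$. The intermediate value theorem finishes the proof.
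\end{proof}

\subsection{Restoring the energy}

The first half of the next proof is the known indefiniteness of the second variation of the energy on a three-dimensional orbit \cite{Ro,AK}. We include it because our fields have low regularity.

\begin{lemma}\label{lem:energy}
Let $U$ be a neighborhood of a point $u$ in a non-trivial orbit. There is a neighborhood $V$ of $u$ such that, for each $v\in V$, some $\chi\in\D^\infty$ satisfies $\chi\cdot v\in U$ and $\E(\chi\cdot v)=\E(u)$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth divergence-free field with flow $\chi_\tau$, and put $\alpha_\tau=(\chi_\tau)_*u^\flat$. Up to an exact form, $\partial_\tau\alpha_\tau=-\iota_Zd\alpha_\tau$. Hence $m(\tau)=\int_M\alpha_\tau(u)\mu$ satisfies
$$m'(\tau)=-\int_Md\alpha_0(Z,\chi_\tau^*u)\,\mu,\qquad m''(0)=-\int_Md\alpha_0(Z,[Z,u])\,\mu .$$
Let $\Pi$ be the $L^2$-projection onto coclosed one-forms. Then
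\begin{align*}
\E(\chi_\tau\cdot u)-\E(u)&=2\big(m(\tau)-m(0)\big)+\norm{\Pi(\alpha_\tau-\alpha_0)}_{L^2}^2\\
&=2m'(0)\tau+\big(m''(0)+\norm{\Pi\iota_Zd\alpha_0}_{L^2}^2\big)\tau^2+o(\tau^2).
\end{align*}
We claim that this difference takes both signs, for suitable fields $Z$ and arbitrarily small $\tau$. This is clear if $m'(0)\neq0$ for some $Z$, so assume that $m'(0)$ always vanishes. The field $u$ cannot vanish identically on the open set $\{\omega\neq0\}$. Hence there is a small chart in which $u^3\omega^3$ has a constant non-zero sign. Take a non-zero cutoff $f$ supported there, and let
$$W=(\cos\ell x_3,\,\pm\sin\ell x_3,\,0),\qquad Z=\mp\ell^{-1}\nabla\times(fW).$$
As $\ell\to\infty$ we have $Z=fW+O(\ell^{-1})$ and $[Z,u]=-fu^3\partial_3W+O(1)$. Since $W\times\partial_3W=(0,0,\pm\ell)$, the coefficient of $\tau^2$ is $\pm\ell\int f^2u^3\omega^3\mu+O(1)$. This proves the claim.

Thus there are smooth divergence-free fields $Z_0$ and $Z_1$, arbitrarily small in $C^\infty$, whose time-one maps respectively decrease and increase the energy of $u$. Let $\chi^\tau$ be the time-one map of $(1-\tau)Z_0+\tau Z_1$. For $\norm{\psi-\id}_k\leq1$ we have
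$$\norm{\chi^\tau\circ\psi-\id}_k\leq C\norm{\chi^\tau-\id}_k+\norm{\psi-\id}_k .$$
So we can fix $Z_0$ and $Z_1$ in such a way that $\chi^\tau\cdot v\in U$ for all $\tau\in[0,1]$ and $v\in U_\eps(u)$, once $\eps$ is small. As $\eps\to0$, the fields $v\in U_\eps(u)$ converge to $u$ in $L^2$. For small $\eps$ they therefore satisfy $\E(\chi^0\cdot v)<\E(u)<\E(\chi^1\cdot v)$. Take $V=U_\eps(u)$ and apply the intermediate value theorem.
\end{proof}

\begin{Remark}
If $g$ has Killing fields, the corresponding momenta are also conserved. Suppose that the energy and these momenta have independent derivatives at $u$ along $\D^\infty\cdot u$. Replacing the path $\chi^\tau$ by a family with several parameters, and the intermediate value theorem by a degree argument, one restores all of them at once. Near such a point, Theorems~\ref{thm:wander} and~\ref{thm:int} then hold on the joint level set.
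\end{Remark}

\section{Wandering solutions within coadjoint orbits}\label{s:wander}

\subsection{Marked fields}

A solution can return close to its initial condition while its particles do not, since the stabilizer of a point of the orbit may be large. The first condition below removes this ambiguity at one particle. The second provides polarizations whose rotation can be observed.

\begin{defi}
A field $u\in\X^k$ is \emph{marked} at $x_0\in M$ if the following hold.
\begin{itemize}
\item[(M1)] There is $\eps_0>0$ such that every $\sigma\in\D^k$ with $\sigma\cdot u=u$ and
$$\norm{H_N(u)\circ\hat\sigma-H_N(u)}_\infty<\eps_0\quad\text{for all }N$$
fixes $x_0$ to first order.
\item[(M2)] There are $\kappa>0$ and probes $p_s=(x_0,\xi^s,\theta)$, $s\in[0,1]$, where $s\mapsto\xi^s$ is an affine segment of non-zero covectors with $\xi^s(\omega)=s$, such that
$$\limsup_n|\re a_n(u,p_s)|\geq\kappa s\quad\text{for every rational }s\in(0,1].$$
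\end{itemize}
\end{defi}

\begin{prop}\label{prop:dense}
For every non-trivial orbit $\Orb$ and every $e$, the marked fields are dense in $\Orb_e$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:action} and Proposition~\ref{prop:H}(d), if $u$ is marked at $x_0$ and $\chi\in\D^\infty$, then $\chi\cdot u$ is marked at $\chi(x_0)$. In view of Lemma~\ref{lem:energy}, it is enough to prove density in $\Orb$. Starting from any point of $\Orb$, we make four arbitrarily small perturbations, and keep the name $u$ for the result of each one. Fix pairwise disjoint infinite subsets $N_1,N_2,N_3$ and $N^s$ of $\N$, where $s$ runs over the rationals in $(0,1]$.

Apply Proposition~\ref{prop:peak} with $N_1$ and $S_1=T^*M\setminus0$. This gives a covector $\zeta_1$, whose base point we call $x_0$. Apply it again with $N_2$ and $S_2=T_{x_0}^*M\setminus\R\zeta_1$ to get $\zeta_2$, and then with $N_3$ and $S_3=T_{x_0}^*M\setminus\operatorname{span}(\zeta_1,\zeta_2)$ to get $\zeta_3$. This is allowed because $\omega(x_0)\neq0$. Each of the three diffeomorphisms fixes $x_0$ to first order, so it preserves the sets $S_j$. It also transports the functions $H_{N_j}$ of the previous steps. Hence the resulting field satisfies
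\begin{equation}\label{eq:gap}
H_{N_j}(u)(\zeta_j)\geq\eps_0+\sup_{S_j\setminus\{\pm\zeta_j\}}H_{N_j}(u),\qquad j=1,2,3,
\end{equation}
for some $\eps_0>0$.

Next, choose independent covectors $\xi,\xi'$ at $x_0$ with $\xi(\omega)=0$ and $\xi'(\omega)=1$. Put $\xi^s=\xi+s\xi'$, fix any $\theta$, and let $w$ be a unit vector in $\ker\xi\cap\ker\xi'$. Take $\kappa>0$ small. For $n\in N^s$ set $\xi_n=\xi^s$ and $c_n=\pm i\kappa w$, with the sign chosen so that
$$\big|\re\big(a_n(u,p_s)+isc_n\big)\big|\geq\kappa s .$$
One of the two signs works, by the triangle inequality. For all other $n$ set $\xi_n=\xi$ and $c_n=0$. Act on $u$ by the diffeomorphism given by Lemma~\ref{lem:insert}. By \eqref{eq:action} and \eqref{eq:insert} the new field satisfies (M2). It still satisfies \eqref{eq:gap}, because $c_n=0$ on $N_1\cup N_2\cup N_3$.

To check (M1), let $\sigma$ be as in that condition. By \eqref{eq:gap} with $j=1$, we have $\hat\sigma\zeta_1=\pm\zeta_1$, and in particular $\sigma(x_0)=x_0$. The sign is positive, since $\sigma_*\omega=\omega$ and $\zeta_1(\omega)\neq0$. It follows that $\hat\sigma$ preserves $S_2$, and the same argument gives $\hat\sigma\zeta_2=\zeta_2$. Then $\hat\sigma$ preserves $S_3$, and $\hat\sigma\zeta_3=\zeta_3$. The $\zeta_j$ form a basis, so $D\sigma(x_0)=\id$.
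\end{proof}

\subsection{The twist argument}

The set of wandering points is open by definition. Theorem~\ref{thm:wander} is therefore a consequence of Proposition~\ref{prop:dense} and the following statement.

\begin{theorem}\label{thm:twist}
Let $u$ be marked and $T>0$. If $\eps>0$ is small enough, then
$$\varphi_t(U_\eps(u))\cap\big(\chi\cdot U_\eps(u)\big)=\emptyset\qquad\text{for all }|t|\geq T\text{ and all }\chi\in\D^\infty .$$
\end{theorem}

\begin{proof}
Suppose that $\varphi_t(\psi\cdot u)=\Psi\cdot u$ with $|t|\geq T$, where $\Psi=\chi\circ\psi'$ and both $\psi$ and $\psi'$ are within distance $\eps$ of the identity. Let $\phi_\tau$ be the particle flow of the solution with initial condition $\psi\cdot u$. The constants $C$ and $c$ below depend on $u$ and its marking, but not on $\eps,\psi,\psi',\chi$ or $t$.

\smallskip
\emph{Step 1: the marked particle returns.} By \eqref{eq:kelvin}, the diffeomorphism $\sigma=\Psi^{-1}\circ\phi_t\circ\psi$ satisfies $\sigma\cdot u=u$. Proposition~\ref{prop:H}(e),(d) give
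$$H_N(\psi\cdot u)\circ\hat\psi=H_N(\Psi\cdot u)\circ\hat\Psi\circ\hat\sigma=H_N(\psi'\cdot u)\circ\hat\psi'\circ\hat\sigma .$$
By Proposition~\ref{prop:H}(c), the left side is within $C\eps$ of $H_N(u)$, and the right side is within $C\eps$ of $H_N(u)\circ\hat\sigma$. If $\eps$ is small, (M1) shows that $\sigma$ fixes $x_0$ to first order. In other words, $\phi_t\circ\psi$ and $\Psi$ have the same value and the same differential at $x_0$.

\smallskip
\emph{Step 2: some direction in each plane almost returns.} Let $g_\tau$ be the inner product $(\phi_\tau\circ\psi)^*g$ on $T_{x_0}M$. For $s\in[0,1]$, let $B^s_\tau$ be the solution of \eqref{eq:ode} on $\ker\xi^s$ for the inner products $g_\tau$. It is the conjugate by $D\psi(x_0)$ of the map that Proposition~\ref{prop:evol} associates with the probe $\psi p_s$. It depends continuously on $(s,\tau)$, and $B^0_\tau=\id$.

By Step 1, the probes $\phi_t\psi p_s$ and $\Psi p_s$ coincide. We compute the polarization of $\varphi_t(\psi\cdot u)=\Psi\cdot u$ at this probe in two ways, using Proposition~\ref{prop:evol} and Lemma~\ref{lem:action}. Cancelling the common differential and recalling that $\chi$ is smooth, we find
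$$B_t^s\big(a_n(u,p_s)+r_n\big)\simeq a_n(u,p_s)+r_n',$$
where $r_n\simeq is\,\eta_n(\psi,p_s)$ and $r_n'\simeq is\,\eta_n(\psi',p_s)$ lie in $\ker\xi^s\otimes\C$. By \eqref{eq:bounds}, the upper limits of $|r_n|$ and $|r_n'|$ are at most $C\eps s$. The factor $s$ in this bound matches the one in (M2).

Let $s\in(0,1]$ be rational. Take real parts, and pass to a subsequence along which the upper limit in (M2) is attained and all terms converge. We get $w\in\ker\xi^s$ such that $w$ and $B_t^sw$ are both within $C\eps s$ of one vector of length at least $\kappa s$. Hence $w\neq0$, and the angle between $w$ and $B_t^sw$, measured with $g$, is at most
$$\eps'=2\arcsin(C\eps/\kappa).$$
We take $\eps$ so small that $\eps'<\pi/2$.

\smallskip
\emph{Step 3: no full turns occur.} Orient $\ker\xi^s$ by $A_{\xi^s}$. For a unit vector $w$ in this plane, let $\Theta(s,w)\in\R$ be the total signed $g$-angle swept by $B^s_\tau w$ as $\tau$ goes from $0$ to $t$. The function $\Theta$ is continuous on a compact set, and $\Theta(0,\cdot)=0$. Moreover,
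\begin{equation}\label{eq:osc}
|\Theta(s,w)-\Theta(s,w')|<\pi .
\end{equation}
This is clear if $w'=\pm w$. Otherwise the vectors $B^s_\tau w$ and $B^s_\tau w'$ remain independent, so the signed angle between them stays in $(0,\pi)$ or in $(-\pi,0)$.

For $j\in\mathbb Z$ consider the closed set
$$E_j=\big\{s\in[0,1]\ \big|\ |\Theta(s,w)-2\pi j|\leq\eps'\text{ for some unit }w\in\ker\xi^s\big\}.$$
Only finitely many of these sets are non-empty. By Step 2 their union contains the rationals in $(0,1]$, so it is all of $[0,1]$. By \eqref{eq:osc} they are pairwise disjoint. Since $0\in E_0$ and $[0,1]$ is connected, $1\in E_0$. Thus there is a unit vector $w\in\ker\xi^1$ with
\begin{equation}\label{eq:small}
|\Theta(1,w)|\leq\eps' .
\end{equation}

\smallskip
\emph{Step 4: the rotation cannot be undone.} By \eqref{eq:turn}, the angular velocity of $B^1_\tau w$ is negative at all times, however large the solution may become. The fields in $U_\eps(u)$ are bounded in $\X^k$. By Theorem~\ref{thm:lwp}, there is $T_0>0$, depending only on $u$, such that $C^{-1}g\leq g_\tau\leq Cg$ for $|\tau|\leq T_0$. During this time, \eqref{eq:turn} bounds the angular velocity above by $-c<0$. Therefore
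$$|\Theta(1,w)|\geq c\min\{T,T_0\},$$
which contradicts \eqref{eq:small} when $\eps$ is small.
\end{proof}

\begin{Remark}
If the construction in Proposition~\ref{prop:dense} starts from a smooth field, the marked field it produces is smooth away from one point. Hence every smooth field with non-zero vorticity, and in particular every such steady solution, is a limit of wandering points of its own orbit and energy level that are $C^k$ everywhere and $C^\infty$ outside a single point.
\end{Remark}

\section{First integrals that are not Casimirs}\label{s:int}

For an infinite set $N\subset\N$, define
$$\I_N(u)=\sup_{T^*M\setminus0}H_N(u).$$
This number is finite by Proposition~\ref{prop:H}(a).

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Parts (e), (b) and (c) of Proposition~\ref{prop:H} show, respectively, that $\I_N$ is conserved, that it is Lipschitz on bounded sets, and that it is continuous for the orbit topology. This proves (1).

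For (2), write $U=U'\cap\Orb_e$ with $U'$ a neighborhood of $u$ in $\Orb$, and let $V$ be given by Lemma~\ref{lem:energy} for $U'$. Apply Proposition~\ref{prop:peak} with $S=T^*M\setminus0$, so that $m=\I_N(u)$, and with $\eps$ such that $U_\eps(u)\subset V$. For each $h\in(m,m']$ we obtain $v'\in V$ with $\I_N(v')=h$, and with $\I_{N'}(v')=\I_{N'}(u)$ whenever $N'$ is disjoint from $N$. Choose $\chi\in\D^\infty$ such that $v=\chi\cdot v'$ lies in $U'$ and has energy $e$. By Proposition~\ref{prop:H}(d), all the integrals take the same values at $v$ and at $v'$. So (2) holds with $c=m'-m$.

For (3), take a point $u$ of the given open set and let $c$ be as in (2). Choose pairwise disjoint non-empty open intervals $L_i\subset(\I_N(u),\I_N(u)+c)$, and put $U_i=\Orb_e\cap\I_N^{-1}(L_i)$. By (1), these sets are invariant and open in both topologies. They are pairwise disjoint, and by (2) each of them meets the given open set.
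\end{proof}

\begin{Remark}
The functionals $\I_N$ vanish on smooth fields and are not integrals of local densities. Their existence is therefore compatible with Serre's classification of the first-order conservation laws of the Euler equations \cite{Se}.
\end{Remark}

\end{document}
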